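\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\newcommand{\Exp}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathsf K}

\title{Reflection Inequalities for the $O(N)$ Model\\ and the Random-Cluster Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In an Ising ferromagnet with a mirror symmetry, a spin is at least as strongly correlated with a spin on its own side as with the image of that spin. This is the inequality of Schrader and Messager--Miracle-Sol\'e, also known as the bunkbed inequality. We determine for which $N$ it holds for all reflection-symmetric $O(N)$ ferromagnets: it does so exactly when $N\leq2$. For every $N\geq3$, including the classical Heisenberg model, it fails on a product $G\,\square\,K_2$ with all couplings equal. It also fails on $\Z^3$ with reflection-symmetric nearest-neighbour couplings. The proof deletes the edges of a path, writes the difference of correlations as the trace of a product of covariances, and evaluates this trace at low temperature in terms of transfer currents and Wronskians of potentials.

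For the random-cluster model, we prove the inequality on every finite graph whenever $q$ is a sum of two powers of two. This includes $q=5,6,8,9,10,12$, and gives monotonicity of the two-point function on $\Z^d$ for these values.
\end{abstract}

\section{Introduction}\label{sec:intro}

Reflection inequalities compare correlations on one side of a mirror with correlations across it. For the Ising model they were found by Schrader \cite{Sch} and by Messager and Miracle-Sol\'e \cite{MMS}; see also \cite{Heg}. They show that the two-point function on $\Z^d$ decreases away from the origin, and they are the usual means of turning infrared bounds into pointwise bounds.

For percolation, the same statement is Kasteleyn's bunkbed conjecture. It was disproved by Gladkov, Pak and Zimin \cite{GPZ}, building on work of Hollom \cite{Hol}. A ferromagnetic interaction and a symmetry are therefore not enough, and one has to ask which models satisfy the inequality.

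We consider this question for the $O(N)$ model and the random-cluster model, in the following common setting. Let $\Omega$ be a compact spin space with a reference probability measure, and let $\K$ be a continuous symmetric kernel on $\Omega$. Let $G=(V,E)$ be a finite graph with horizontal couplings $J_e\in[0,\infty)$ and vertical couplings $h_x\in[0,\infty]$. Every vertex $x$ carries two spins $\sigma_x,\sigma'_x\in\Omega$, one in each layer of $G\,\square\,K_2$. A configuration has weight
\begin{equation}\label{eq:weight}
\exp\Bigl(\sum_{xy\in E}J_{xy}\bigl(\K(\sigma_x,\sigma_y)+\K(\sigma'_x,\sigma'_y)\bigr)
+\sum_{x\in V}h_x\K(\sigma_x,\sigma'_x)\Bigr).
\end{equation}
If $h_x=\infty$, we call $x$ a \emph{post}. Its vertical term is then dropped, and $\sigma_x=\sigma'_x$ is a single spin. We write $\langle\cdot\rangle$ for expectation and put
\[
\Delta(u,v)=\langle\K(\sigma_u,\sigma_v)\rangle-\langle\K(\sigma_u,\sigma'_v)\rangle .
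\]
The \emph{reflection inequality} is the assertion that $\Delta(u,v)\geq0$.

This setting contains the usual lattice reflections. Edges that cross the mirror are vertical, and sites on the mirror are posts. The coupling of an edge inside the mirror is shared equally between the layers.

\begin{thm}[Schrader, Messager--Miracle-Sol\'e, H\"aggstr\"om \cite{Sch,MMS,Hag}]
The Ising model satisfies the reflection inequality for every graph and all couplings.
\end{thm}

Our first model is the $O(N)$ model. Here $\Omega=S^{N-1}\subset\R^N$ carries the uniform measure and $\K(\sigma,\tau)=\sigma\cdot\tau$. The cases $N=1,2,3$ are the Ising, plane rotator and classical Heisenberg models.

\begin{problem}\label{prob:ON}
For which $N$ does the $O(N)$ model satisfy the reflection inequality for every graph and all couplings?
\end{problem}

The case $N=2$ is covered by classical methods \cite{Gin,Dun,KPV,MMP}. To our knowledge, no case with $N\geq3$ has been decided. Lees and Taggi \cite{LT} used reflection positivity to obtain monotonicity properties along the axes of a torus for every $N$, but that method does not compare arbitrary pairs of points. Sylvester \cite{Syl} showed that Ginibre's general inequalities fail for non-abelian spins. His examples obstruct a method of proof and do not give a counterexample for two-point functions. In the other direction, Abdesselam \cite{Abd} proved Ginibre-type inequalities for every $N$ in an asymptotic Gaussian regime. For a recent example of the difficulties caused by the lack of correlation inequalities when $N\geq3$, see \cite{GM}.

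Our first theorem answers Problem~\ref{prob:ON}.

\begin{thm}\label{thm:ON}
The $O(N)$ model satisfies the reflection inequality for every graph and all couplings if and only if $N\leq2$.

Moreover, for each $N\geq3$ there is $\beta_0>0$ with the following property. For every $0<\beta<\beta_0$, there are a finite connected simple graph $G$ and vertices $u,v$ such that the $O(N)$ model on $G\,\square\,K_2$, with all couplings equal to $\beta$, has
\[
\langle\sigma_u\cdot\sigma_v\rangle<\langle\sigma_u\cdot\sigma'_v\rangle .
\]
\end{thm}

The counterexample can also be placed in the cubic lattice. Let $\vartheta$ be the reflection of $\Z^d$ in the hyperplane $\{x_1=0\}$.

\begin{corollary}\label{cor:lattice}
Let $N\geq3$ and $d\geq3$. There are finitely supported, nonnegative, $\vartheta$-invariant nearest-neighbour couplings on $\Z^d$, and sites $u,v$ in the half-space $\{x_1>0\}$, for which the $O(N)$ model has
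$\langle\sigma_u\cdot\sigma_v\rangle<\langle\sigma_u\cdot\sigma_{\vartheta v}\rangle$.
\end{corollary}

Our method has parallels with the work of \c{C}i\c{c}eksiz and Ravichandran \cite{CR} on negative correlation in random forests. They delete two marked edges and express the Rayleigh difference through a crossing event and a covariance in the remaining graph. They then expand at large fugacity. The leading coefficient is a squared transfer current. When it vanishes, the next coefficient is built from the Wronskians
\begin{equation}\label{eq:wronskian}
v(x)\,w(y)-v(y)\,w(x)
\end{equation}
of two potentials $v,w$. We also delete marked edges, in our case a whole path, although we use none of their theorems. In \cite{CR} the Wronskians appear squared and give positivity. Here they appear as angles of rotation, and we use them to cancel the positive terms.

Our second model is the random-cluster model. It gives an edge set $A$ the weight $q^{k(A)}\prod_{e\in A}z_e$, where $k(A)$ is the number of components and $z_e\geq0$. On $G\,\square\,K_2$, the two copies of each edge of $G$ receive the same weight. Vertical weights are arbitrary, and the vertical edge at a post is always open. We write $v'$ for the copy of $v$ in the second layer, and $\phi$ for the resulting probability measure.

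\begin{problem}[Ayyer--Linusson--Ravichandran \cite{ALR}]\label{prob:RC}
For which parameters does $\phi(u\leftrightarrow v)\geq\phi(u\leftrightarrow v')$ hold on every graph?
\end{problem}

H\"aggstr\"om \cite{Hag} proved the inequality for $q=2$, and \cite{ALR} shows that it fails for $0.56<q<1.43$. We prove it for infinitely many values of $q$.

\begin{thm}\label{thm:RC}
Let $q=2^j+2^k$ for integers $j,k\geq0$. Then $\phi(u\leftrightarrow v)\geq\phi(u\leftrightarrow v')$ for every finite graph $G$, all weights and posts as above, and all $u,v\in V$.
\end{thm}

\begin{corollary}\label{cor:monotone}
Let $q=2^j+2^k$ and $d\geq2$. Let $\phi^0$ be the free random-cluster measure on $\Z^d$ with any common edge weight, and put $g(x)=\phi^0(0\leftrightarrow x)$. Then
\[
g(x)\geq g(x+\mathbf e_1)\quad\text{if }x_1\geq0,
\qquad\qquad
g(x)\geq g(x+\mathbf e_1-\mathbf e_2)\quad\text{if }x_1\geq x_2 .
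\]
\end{corollary}

Two limitations should be stated. Theorem~\ref{thm:RC} answers only part of Problem~\ref{prob:RC}; for instance, it says nothing about $q=7$. Also, the couplings in Corollary~\ref{cor:lattice} are not translation invariant, and we do not decide the inequality for the homogeneous $O(N)$ model on $\Z^d$.

\section*{Statement of AI use}
This paper was written by an AI system. No step of the proofs relies on a computer calculation.

\section{Overview of the Proofs}

For the $O(N)$ model, we join $u$ to $v$ by a path of weak edges and tie each vertex of the path strongly to a post. The same post may be used many times, as in \cite{Hol,GPZ}. Once the weak edges are deleted, the vertices of the path are independent given the posts. The leading term of $\Delta(u,v)$ is then the expected trace of a product of conditional covariance matrices. Each of these is close to a multiple of
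\[
Q_\sigma=I-\sigma\sigma^T,
\]
the projection onto the tangent space at the spin $\sigma$ of the relevant post. So we need a product of such projections whose expected trace is negative under some ferromagnetic measure.

At low temperature, the posts fluctuate as a Gaussian free field $\theta$. Running many times around a loop of posts produces a matrix $e^{-tB}$. The symmetric part of $B$ records the increments of $\theta$ along the loop, and the antisymmetric part is a sum of Wronskians \eqref{eq:wronskian}. We use three kinds of loops.
\begin{enumerate}
\item Loops of the first kind damp all but two tangent directions. They reduce every $N\geq3$ to a calculation with $2\times2$ matrices.
\item A long cycle produces a scalar multiple of a nearly uniform random rotation $R$ of the plane. For a symmetric matrix $F$, averaging $RFR$ leaves only the traceless part of $F$. This is the mechanism of the spin echo \cite{Hahn}.
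\item Going back and forth between two posts supplies the matrix $F$.
\end{enumerate}
With four such matrices, the surviving term is a positive multiple of $X^2+4XY+Y^2$, where $X$ and $Y$ are products of transfer currents. On a star with three leaves we can arrange $X=1$ and $Y=-1$.

For the positive results, we pass to sums and differences of the two layers, following Ginibre \cite{Gin}. We split the spin observables into two blocks and reverse the sign of the differences in one block. Every term in the expansion of $\Delta$ is then nonnegative.

\subsection*{Organization of the Paper}
Section~\ref{sec:deleted} reduces the $O(N)$ problem to products of projections. Section~\ref{sec:ON} evaluates these products and proves the negative results. Section~\ref{sec:RC} proves the positive results, including the case $N\leq2$. Section~\ref{sec:conclusion} lists what remains open.

\section{Preliminary Lemmas on Deleted Paths}\label{sec:deleted}

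Throughout this section and the next, $N\geq3$. Let $T$ be a finite set and let $W_{ab}\geq0$ be couplings between its elements. Let $\nu_W$ be the $O(N)$ measure on $(S^{N-1})^T$ with weight $\exp(\sum_{\{a,b\}}W_{ab}\,\sigma_a\cdot\sigma_b)$. A \emph{word} is a sequence $a_1,\dots,a_L$ in $T$, with repetitions allowed.

Given a word with $L\geq2$, we build a system of the form \eqref{eq:weight}.
\begin{itemize}
\item The elements of $T$ are posts, with horizontal couplings $W_{ab}/2$.
\item There are further vertices $x_1,\dots,x_L$, each with vertical coupling $h<\infty$.
\item The edge $x_ia_i$ has coupling $\kappa$.
\item The marked edges $x_ix_{i+1}$, for $1\leq i<L$, have coupling $\varepsilon$.
\end{itemize}
For a unit vector $\sigma$, let
\[
A_{\kappa,h}(\sigma)=\Exp\bigl[(\tau-\tau')(\tau-\tau')^T\bigr],
\]
where $(\tau,\tau')$ has density proportional to $\exp(\kappa\,\sigma\cdot(\tau+\tau')+h\,\tau\cdot\tau')$ on $S^{N-1}\times S^{N-1}$. This matrix is continuous in $(\kappa,h,\sigma)$.

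\begin{lemma}\label{lem:deletion}
For $0<\varepsilon\leq1$,
\[
\Delta(x_1,x_L)=\frac12\Bigl(\frac\varepsilon2\Bigr)^{L-1}
\Bigl(\Exp_{\nu_W}\tr\bigl(A_{\kappa,h}(\sigma_{a_1})\cdots A_{\kappa,h}(\sigma_{a_L})\bigr)+O(\varepsilon)\Bigr),
\]
where the implied constant depends only on $L$.
\end{lemma}

\begin{proof}
Put $p_i=\sigma_{x_i}+\sigma'_{x_i}$ and $d_i=\sigma_{x_i}-\sigma'_{x_i}$. The symmetry between the layers gives $\Delta(x_1,x_L)=\frac12\langle d_1\cdot d_L\rangle$. Let $\langle\cdot\rangle_0$ denote expectation after the marked edges are deleted. Then
\[
\langle d_1\cdot d_L\rangle=\frac{\langle(d_1\cdot d_L)\,e^{\varepsilon U}\rangle_0}{\langle e^{\varepsilon U}\rangle_0},
\qquad
U=\frac12\sum_{i=1}^{L-1}(p_i\cdot p_{i+1}+d_i\cdot d_{i+1}),
\]
and $|U|\leq2(L-1)$.

In the deleted graph, exchanging $\sigma_{x_i}$ and $\sigma'_{x_i}$ for a single $i$ preserves the measure. It fixes $p_i$ and changes the sign of $d_i$. Consider a term of the expansion of $e^{\varepsilon U}$ in which $d_i\cdot d_{i+1}$ has exponent $k_i$. The exchange at $x_1$ shows that this term contributes zero to the numerator unless $k_1$ is odd. The exchange at $x_i$, for $1<i<L$, shows that it contributes zero unless $k_{i-1}+k_i$ is even. Hence every $k_i$ must be odd, and the only contribution of order at most $L-1$ is
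\[
\Bigl(\frac\varepsilon2\Bigr)^{L-1}\Bigl\langle(d_1\cdot d_L)\prod_{i=1}^{L-1}d_i\cdot d_{i+1}\Bigr\rangle_0
=\Bigl(\frac\varepsilon2\Bigr)^{L-1}\bigl\langle\tr(d_1d_1^T\cdots d_Ld_L^T)\bigr\rangle_0 .
\]

By rotation invariance, integrating out $x_i$ in the deleted graph gives a constant. So the posts have law $\nu_W$. Given the posts, the $d_i$ are independent, and $d_id_i^T$ has mean $A_{\kappa,h}(\sigma_{a_i})$. The bound on $U$ controls both the Taylor remainder and the denominator.
\end{proof}

\begin{lemma}\label{lem:projection}
As $\kappa\to\infty$, we have $\frac\kappa2A_{\kappa,0}(\sigma)\to Q_\sigma$ uniformly in $\sigma$.
\end{lemma}

\begin{proof}
When $h=0$, the spins $\tau$ and $\tau'$ are independent, so $\frac12A_{\kappa,0}(\sigma)$ is the covariance matrix of $\tau$. With $t=\sigma\cdot\tau$, this matrix equals
\[
\frac{\Exp[1-t^2]}{N-1}\,Q_\sigma+\Var(t)\,\sigma\sigma^T .
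\]
The density of $t$ is proportional to $e^{\kappa t}(1-t^2)^{(N-3)/2}$. Thus $\kappa(1-t)$ converges, with all its moments, to a Gamma variable of mean $(N-1)/2$. It follows that $\kappa\,\Exp[1-t^2]\to N-1$ and $\Var(t)=O(\kappa^{-2})$.
\end{proof}

By these two lemmas, the reflection inequality fails once we find couplings $W$ and a word with
\begin{equation}\label{eq:goal}
\Exp_{\nu_W}\tr\bigl(Q_{\sigma_{a_1}}\cdots Q_{\sigma_{a_L}}\bigr)<0 .
\end{equation}
Indeed, we take $h=0$, then choose $\kappa$ large, and then choose $\varepsilon$ small.

\section{The \texorpdfstring{$O(N)$}{O(N)} Model at Large Coupling}\label{sec:ON}

\subsection{A Negative Trace}

We begin with the electrical notation. A \emph{network} is a finite connected graph with vertex set $T$, a root $o$, and conductances $c_{xy}>0$. Its $n$-dimensional \emph{free field} is the Gaussian family $\theta_x\in\R^n$ with $\theta_o=0$ and density proportional to
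\[
\exp\Bigl(-\frac12\sum_{xy}c_{xy}|\theta_x-\theta_y|^2\Bigr).
\]
The $n$ coordinates are independent random potentials. In each coordinate, the covariance of $\theta_x-\theta_y$ and $\theta_z-\theta_w$ is the voltage between $z$ and $w$ when a unit current flows from $x$ to $y$. As in \cite{CR}, we call this quantity a transfer current. Subnetworks that meet only at $o$ carry independent fields.

A \emph{loop} is a sequence $\gamma=(y_0,y_1,\dots,y_k)$ in $T$ with $y_k=y_0$. It need not follow edges of the network. Writing $\theta_i$ for $\theta_{y_i}$, we define
\begin{align}
B_\gamma&=\sum_{i=0}^{k-1}\theta_{i+1}(\theta_{i+1}-\theta_i)^T\notag\\
&=\frac12\sum_{i=0}^{k-1}(\theta_{i+1}-\theta_i)(\theta_{i+1}-\theta_i)^T
+\frac12\sum_{i=0}^{k-1}\bigl(\theta_i\theta_{i+1}^T-\theta_{i+1}\theta_i^T\bigr).\label{eq:B}
\end{align}
The second equality holds because the loop is closed. The first sum in \eqref{eq:B} is positive semidefinite. The second is antisymmetric, and its entries are sums of Wronskians \eqref{eq:wronskian} of two coordinates of $\theta$. In particular, $\|e^{-tB_\gamma}\|\leq1$ for $t\geq0$, where $\|\cdot\|$ is the operator norm. For the loop $\gamma=(x,y,x)$,
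\begin{equation}\label{eq:backforth}
B_\gamma=(\theta_x-\theta_y)(\theta_x-\theta_y)^T .
\end{equation}

Let $\mathcal E_n$ be the set of all numbers
\begin{equation}\label{eq:En}
\Exp\tr\bigl(e^{-t_1B_{\gamma_1}}\cdots e^{-t_rB_{\gamma_r}}\bigr),
\end{equation}
taken over all networks with their $n$-dimensional free fields, all loops $\gamma_1,\dots,\gamma_r$, and all $t_1,\dots,t_r\geq0$. We first show that these numbers arise from the $O(N)$ model.

\begin{lemma}\label{lem:gaussian}
Every element of $\mathcal E_{N-1}$ is a limit of numbers of the form $\Exp_{\nu_W}\tr(Q_{\sigma_{a_1}}\cdots Q_{\sigma_{a_L}})$, in which the positive couplings $W_{ab}$ form a connected graph.
\end{lemma}

\begin{proof}
Consider the number \eqref{eq:En} with $n=N-1$. Take $W=mc$, where $m\to\infty$. The trace of a product of the $Q_{\sigma_a}$ is invariant under a common rotation of the spins, so we may fix $\sigma_o=\mathbf e_N$. Write
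\[
\sigma_x=(m^{-1/2}\theta_x,\ z_x)\in\R^n\times\R .
\]
The weight of $\nu_W$ is proportional to $\exp(-\frac m2\sum c_{xy}|\sigma_x-\sigma_y|^2)$. It has a unique maximum, at the constant configuration, and this maximum is nondegenerate. By Laplace's method, all the $z_x$ are positive with probability tending to one, and $\theta$ converges in law to the free field. In what follows, all $z_x$ are positive and error terms are uniform for bounded $\theta$. In particular, $z_x=1+O(m^{-1})$.

We parametrize the tangent space $\sigma_x^\perp$ by its first $n$ coordinates. The vector with coordinates $\xi\in\R^n$ is
\[
\bigl(\xi,\ -m^{-1/2}\,\xi\cdot\theta_x/z_x\bigr),
\]
and its inner product with $\sigma_y$ is $m^{-1/2}\,\xi\cdot(\theta_y-\theta_xz_y/z_x)$. Hence the map $Q_{\sigma_y}\colon\sigma_x^\perp\to\sigma_y^\perp$ has matrix
\begin{equation}\label{eq:step}
I-\frac1m\,\theta_y\Bigl(\theta_y-\frac{z_y}{z_x}\theta_x\Bigr)^T
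=I-\frac1m\,\theta_y(\theta_y-\theta_x)^T+O(m^{-2}).
\end{equation}
Applying the projections in order once around a loop $\gamma$ gives $I-B_\gamma/m+O(m^{-2})$. Going around it $\lfloor tm\rfloor$ times gives $e^{-tB_\gamma}+o(1)$.

We now choose the word, reading from right to left. Start at $o$, jump to the first vertex of $\gamma_r$, and go around $\gamma_r$ exactly $\lfloor t_rm\rfloor$ times. Do the same with $\gamma_{r-1},\dots,\gamma_1$, and finally jump back to $o$. By \eqref{eq:step}, each of the $r+1$ jumps contributes $I+O(m^{-1})$.

The product begins and ends with $Q_{\sigma_o}$, so its trace is its trace on $\sigma_o^\perp=\R^n$. This trace converges to $\tr(e^{-t_1B_{\gamma_1}}\cdots e^{-t_rB_{\gamma_r}})$, uniformly for bounded $\theta$. A product of orthogonal projections has trace at most $N$ in absolute value, so the expectations converge as well.
\end{proof}

The next lemma removes the dependence on the dimension.

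\begin{lemma}\label{lem:dimension}
For every $n\geq2$, the set $\mathcal E_2$ is contained in the closure of $\mathcal E_n$.
\end{lemma}

\begin{proof}
Let $n>2$, and take a network, loops and times that define an element of $\mathcal E_2$. Attach new leaves $w_1,\dots,w_{n-2}$ to $o$ with unit conductances, and consider the $n$-dimensional free field. The vectors $\theta_{w_i}$ are independent standard Gaussian vectors, and they are independent of the field on the original network. The loop $(o,w_1,o,w_2,\dots,w_{n-2},o)$ has matrix
\[
D=\sum_{i=1}^{n-2}\theta_{w_i}\theta_{w_i}^T .
\]
Almost surely, the kernel of $D$ is a plane $P$. As $s\to\infty$, the matrix $e^{-sD}$ converges to the orthogonal projection $\Pi$ onto $P$.

For each integer $k\geq1$ and each $s\geq0$, the number
\[
\Exp\tr\prod_{i=1}^r\bigl(e^{-sD}\,e^{-t_iB_{\gamma_i}/k}\,e^{-sD}\bigr)^k
\]
belongs to $\mathcal E_n$. All factors are contractions, so we may use bounded convergence to let first $s\to\infty$ and then $k\to\infty$. On $P$ we have $\Pi e^{-tB/k}\Pi=I-\frac tk\Pi B\Pi+O(k^{-2})$. The limit is therefore the expected trace on $P$ of $\prod_i\exp(-t_i\Pi B_{\gamma_i}\Pi)$.

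By its definition, $\Pi B_\gamma\Pi$ is the matrix $B_\gamma$ computed from the field $\Pi\theta$. Given $P$, this field is a two-dimensional free field on the original network. So the limit is the given element of $\mathcal E_2$.
\end{proof}

From now on $n=2$, and we identify $\R^2$ with $\mathbb C$. We next study a long cycle. The calculation is a discrete form of L\'evy's formula for the area of a Brownian loop \cite{Lev}.

\begin{lemma}\label{lem:cycle}
Let $M\geq4$. Consider a cycle of $M$ edges through $o$, each of conductance $M$, and let $\gamma$ go once around it. For each $t>0$ there is a random rotation $R$ of the plane, determined by the field on the cycle, such that
\begin{enumerate}
\item $\Exp\,\|e^{-tB_\gamma}-e^{-t/2}R\|\to0$ as $M\to\infty$ with $t$ fixed;
\item $\Exp[R^2]=\rho I$, where $0\leq\rho\leq(1+t^2/16)^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\theta_0,\dots,\theta_{M-1}$ be the field along the cycle, with indices taken modulo $M$. By \eqref{eq:B},
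\[
B_\gamma=S+\mathcal A\begin{pmatrix}0&1\\-1&0\end{pmatrix},
\qquad
S=\frac12\sum_j(\theta_{j+1}-\theta_j)(\theta_{j+1}-\theta_j)^T,
\qquad
\mathcal A=\frac12\operatorname{Im}\sum_j\overline{\theta_j}\,\theta_{j+1}.
\]
Let $R=\exp(-t(B_\gamma-S))$, which is the rotation through the angle $t\mathcal A$.

The increments of $\theta$ are independent Gaussian vectors of covariance $I/M$, conditioned to have sum zero. Hence $2S$ has the law of $M^{-1}\sum_{j=1}^{M-1}\xi_j\xi_j^T$, where the $\xi_j$ are independent standard Gaussian vectors. It follows that $\Exp\|S-I/2\|\to0$. Duhamel's formula for the two contraction semigroups gives
\[
\|e^{-tB_\gamma}-e^{-t/2}R\|\leq t\,\|S-I/2\|,
\]
which proves the first assertion.

For the second, write $\theta_j=\sum_{k=0}^{M-1}\zeta_ke^{2\pi ijk/M}$. The condition $\theta_0=0$ determines $\zeta_0$. The density of the other coefficients is proportional to
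\[
\exp\Bigl(-2M^2\sum_{k=1}^{M-1}|\zeta_k|^2\sin^2\frac{\pi k}M\Bigr).
\]
Also, $\mathcal A=\frac M2\sum_k|\zeta_k|^2\sin(2\pi k/M)$. Thus
\[
\mathcal A=\sum_{k=1}^{M-1}\lambda_kE_k,
\qquad
\lambda_k=\frac{\cot(\pi k/M)}{2M},
\]
where the $E_k$ are independent exponential variables of mean one. Since $\lambda_{M-k}=-\lambda_k$,
\[
\rho:=\Exp\,e^{2it\mathcal A}=\prod_{1\leq k<M/2}\frac1{1+4t^2\lambda_k^2}.
\]
This number is real, so $\Exp[R^2]=\rho I$. Finally, $x\cot x$ decreases on $(0,\pi/4]$, and so $\lambda_1\geq1/8$ for $M\geq4$.
\end{proof}

For a symmetric $2\times2$ matrix $F$, write $F=fI+F^\circ$ with $F^\circ$ traceless. The matrix $F^\circ$ is a multiple of a reflection, so $RF^\circ R=F^\circ$ for every rotation $R$. For the rotation in Lemma~\ref{lem:cycle}, we obtain
\begin{equation}\label{eq:echo}
\Exp[RFR]=\rho fI+F^\circ .
\end{equation}
When $t$ is large, the scalar part is almost entirely removed. The following lemma computes what remains.

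\begin{lemma}\label{lem:quartic}
Let $u_1,\dots,u_4$ be differences $\theta_x-\theta_y$ of a two-dimensional free field, and let $g_{ij}$ be the transfer current between $u_i$ and $u_j$. Put $F_i=\exp(-\delta u_iu_i^T)$. Then
\[
\lim_{\delta\downarrow0}\delta^{-4}\,\Exp\tr(F_1^\circ F_2^\circ F_3^\circ F_4^\circ)=8\,(X^2+4XY+Y^2),
\]
where $X=g_{12}g_{34}$ and $Y=g_{14}g_{23}$.
\end{lemma}

\begin{proof}
Put $S_i=u_iu_i^T-\frac12|u_i|^2I$. Then
\[
F_i^\circ=-\frac{1-e^{-\delta|u_i|^2}}{|u_i|^2}\,S_i ,
\]
and dominated convergence shows that the limit is $\Exp\tr(S_1S_2S_3S_4)$.

As a map of $\mathbb C$, the matrix $S_i$ sends $z$ to $\frac12u_i^2\bar z$. The product $S_1S_2S_3S_4$ is therefore multiplication by $\frac1{16}u_1^2\bar u_2^2u_3^2\bar u_4^2$. Its trace as a real matrix is $\frac18\operatorname{Re}(u_1^2\bar u_2^2u_3^2\bar u_4^2)$.

We have $\Exp[u_iu_j]=0$ and $\Exp[u_i\bar u_j]=2g_{ij}$. By Wick's formula, we must sum over the $24$ matchings of $u_1,u_1,u_3,u_3$ with $\bar u_2,\bar u_2,\bar u_4,\bar u_4$. In four of them, both copies of $u_1$ are matched with $\bar u_2$. In four others, both are matched with $\bar u_4$. The remaining sixteen are mixed. Hence
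\[
\Exp[u_1^2\bar u_2^2u_3^2\bar u_4^2]=2^4\,(4X^2+16XY+4Y^2),
\]
and the formula follows.
\end{proof}

We can now assemble the counterexample.

\begin{prop}\label{prop:negative}
For every $N\geq3$, there are couplings $W$ forming a connected graph, and a word, for which \eqref{eq:goal} holds.
\end{prop}

\begin{proof}
By Lemmas~\ref{lem:gaussian} and~\ref{lem:dimension}, it is enough to find a negative element of $\mathcal E_2$.

Take a star with centre $o$, leaves $1,2,3$, and unit conductances. The vectors $\theta_1,\theta_2,\theta_3$ are independent standard Gaussian vectors. Set
\[
u_1=\theta_1-\theta_2,\qquad u_2=\theta_1-\theta_3,\qquad u_3=\theta_2-\theta_3,\qquad u_4=\theta_2-\theta_o .
\]
Then $g_{12}=g_{23}=g_{34}=1$ and $g_{14}=-1$. Thus $X=1$ and $Y=-1$, and the limit in Lemma~\ref{lem:quartic} is $-16$. Fix $\delta>0$ so small that
\[
\eta:=-\Exp\tr(F_1^\circ F_2^\circ F_3^\circ F_4^\circ)>0 .
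\]
Next, fix $t$ so large that $8(1+t^2/16)^{-1}\leq\eta/2$.

Attach to $o$ four cycles as in Lemma~\ref{lem:cycle}, disjoint from each other and from the star except at $o$. Let $B_1,\dots,B_4$ be their loop matrices and $R_1,\dots,R_4$ their rotations. By \eqref{eq:backforth}, the number
\[
\Phi_M=\Exp\tr\prod_{i=1}^4\bigl(e^{-tB_i}F_i\,e^{-tB_i}\bigr)
\]
belongs to $\mathcal E_2$. All factors are contractions, so Lemma~\ref{lem:cycle}(1) gives
\[
\Phi_M=e^{-4t}\,\Exp\tr\prod_{i=1}^4(R_iF_iR_i)+o(1)
\qquad(M\to\infty).
\]

The four rotations and the field on the star are independent. Write $F_i=f_iI+F_i^\circ$. Conditioning on the star and applying \eqref{eq:echo}, we get
\[
\Exp\tr\prod_{i=1}^4(R_iF_iR_i)=\Exp\tr\prod_{i=1}^4(\rho f_iI+F_i^\circ).
\]
Here $|f_i|\leq1$, and both $F_i^\circ$ and $\rho f_iI+F_i^\circ=\rho F_i+(1-\rho)F_i^\circ$ have norm at most one. Replacing the four factors one at a time shows that the right side differs from $-\eta$ by at most $8\rho\leq\eta/2$. Therefore
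\[
\Phi_M\leq-\tfrac12\eta\,e^{-4t}+o(1),
\]
which is negative for large $M$.
\end{proof}

\subsection{Equal Couplings and the Cubic Lattice}

It remains to remove the posts and the unequal couplings. For percolation, pendant vertices are used to imitate posts in \cite{Hol,GPZ}. We use the same device.

\begin{lemma}\label{lem:simple}
Fix $\beta>0$. Let $G_0$ be a finite connected loopless multigraph in which every multiple edge has a post as an endpoint. Suppose that all horizontal couplings equal $\beta$, and that $h_x=\beta$ at every vertex that is not a post. If $\Delta(u,v)<0$ for two such vertices $u,v$, then the same inequality holds on a finite connected simple graph with no posts and all couplings equal to $\beta$.
\end{lemma}

\begin{proof}
For each post $a$ and each edge $e$ at $a$, create a new post $a_e$ and move the end of $e$ from $a$ to $a_e$. Join $a$ to $a_e$ by $r$ paths of length two. Give the new edges, and the vertical edges at the middle vertices, coupling $\beta$. The resulting graph is simple and connected.

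Integrating out one middle vertex gives the factor
\[
\iint\exp\bigl(\beta\,y\cdot(\tau+\tau')+\beta\,\tau\cdot\tau'\bigr)\,d\tau\,d\tau',
\qquad y=\sigma_a+\sigma_{a_e}.
\]
This is a power series in $|y|^2$ with positive coefficients, so it is maximal exactly when $\sigma_{a_e}=\sigma_a$. Consider the probability measure on the post spins that is proportional to the product of all these factors. The pairs $\{a,a_e\}$ form disjoint stars. As $r\to\infty$, this measure therefore converges weakly to the one in which the $\sigma_a$ are independent and uniform and $\sigma_{a_e}=\sigma_a$. The remaining weight is continuous and positive. Hence $\Delta(u,v)$ converges to its value on $G_0$, and we fix $r$ for which it is negative.

Now replace each post $a$ by an ordinary vertex with $h_a=\beta$, and give it $r'$ pendant neighbours, again with all couplings $\beta$. Each pendant vertex contributes
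\[
\psi(\sigma_a,\sigma_a')=\iint e^{\beta\sigma_a\cdot\tau}\,e^{\beta\tau\cdot\tau'}\,e^{\beta\tau'\cdot\sigma_a'}\,d\tau\,d\tau'.
\]
The kernel $e^{\beta\tau\cdot\tau'}$ is strictly positive definite, so it defines an inner product on continuous functions. In this inner product, the functions $\tau\mapsto e^{\beta\sigma\cdot\tau}$ are distinct and have a common norm. By the Cauchy--Schwarz inequality, $\psi$ is maximal exactly on the diagonal. Letting $r'\to\infty$ recovers the posts, by the same weak convergence argument. So $\Delta(u,v)<0$ for large $r'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ON} for $N\geq3$]
Take $W$ and a word from Proposition~\ref{prop:negative}. Necessarily $L\geq2$. By Lemma~\ref{lem:projection}, we can fix $\kappa$ with
\[
\Exp_{\nu_W}\tr\bigl(A_{\kappa,0}(\sigma_{a_1})\cdots A_{\kappa,0}(\sigma_{a_L})\bigr)<0 .
\]
Given $\beta>0$, form a multigraph with $\lceil W_{ab}/(2\beta)\rceil$ edges between the posts $a$ and $b$, with $\lceil\kappa/\beta\rceil$ edges between $x_i$ and $a_i$, and with one edge between $x_i$ and $x_{i+1}$. Give all these edges coupling $\beta$, and put $h_{x_i}=\beta$.

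This is the system of Section~\ref{sec:deleted} with $\varepsilon=h=\beta$, and with the other parameters tending to $W$ and $\kappa$ as $\beta\to0$. By Lemma~\ref{lem:deletion} and continuity, $\beta^{1-L}\Delta(x_1,x_L)$ has a negative limit. Thus $\Delta(x_1,x_L)<0$ for all sufficiently small $\beta$, and Lemma~\ref{lem:simple} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lattice}]
We may take $d=3$, since couplings are allowed to vanish. Use the system of Section~\ref{sec:deleted} with $h=0$ and $\Delta(x_1,x_L)<0$. Label its vertices $1,\dots,\ell$, and let $J_{ij}$ be its horizontal couplings. Define
\[
V_i=\{(1,i,j):1\leq j\leq\ell\}\cup\{(2,j,i):1\leq j\leq\ell\}.
\]
These sets are disjoint. Each is connected, since $(1,i,i)$ is adjacent to $(2,i,i)$. For $i<j$, the edge from $(1,i,j)$ to $(2,i,j)$ joins $V_i$ to $V_j$, and we give it coupling $J_{ij}$.

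Put coupling $s$ on a spanning tree of each $V_i$. If $i$ is a post, also put coupling $s$ on the edge from $(0,i,1)$ to $(1,i,1)$. Reflect all these couplings by $\vartheta$, and set the others to zero.

The edges with coupling $s$ form a forest. As $s\to\infty$, each tree of this forest becomes a single spin, and we recover the original two-layer system. Choosing $u$ and $v$ in the sets that represent $x_1$ and $x_L$ gives the strict inequality for large $s$.
\end{proof}

\section{Random-Cluster Measure with \texorpdfstring{$q=2^j+2^k$}{q=2\^{}j+2\^{}k}}\label{sec:RC}

We return to the general weight \eqref{eq:weight}. Suppose that
\[
\K(\sigma,\tau)=\sum_\alpha f_\alpha(\sigma)f_\alpha(\tau)
\]
for finitely many continuous real functions $f_\alpha$. Given signs $\epsilon_\alpha\in\{\pm1\}$, define functions of a pair of spins by
\[
p_\alpha=f_\alpha(\sigma)+f_\alpha(\sigma'),
\qquad
d_\alpha=\epsilon_\alpha\bigl(f_\alpha(\sigma)-f_\alpha(\sigma')\bigr).
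\]
Let $\mu_x$ be the measure on $\Omega^2$ with density $\exp(h_x\K(\sigma,\sigma'))$. If $x$ is a post, let $\mu_x$ be the reference measure on the diagonal.

The following criterion is Ginibre's expansion \cite{Gin}. The use of opposite signs for two groups of components goes back to the work on vector spins in \cite{Dun,KPV}.

\begin{lemma}\label{lem:criterion}
Suppose the signs can be chosen so that every monomial in the $p_\alpha$ and $d_\alpha$ has a nonnegative integral against every $\mu_x$. Then $\Delta(u,v)\geq0$ for all $u,v$.
\end{lemma}

\begin{proof}
For any choice of signs,
\[
\K(\sigma_x,\sigma_y)+\K(\sigma_x',\sigma_y')
=\frac12\sum_\alpha\bigl(p_\alpha(x)p_\alpha(y)+d_\alpha(x)d_\alpha(y)\bigr).
\]
The symmetry between the layers gives $\Delta(u,v)=\frac12\sum_\alpha\langle d_\alpha(u)d_\alpha(v)\rangle$. Expand the horizontal part of \eqref{eq:weight} as a power series. Each term of the numerator is a nonnegative coefficient times a product, over the vertices $x$, of integrals of monomials against $\mu_x$.
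\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:RC}]
Consider the Potts model, in which $|\Omega|=q$ and $\K(\sigma,\tau)=\mathbf 1_{\sigma=\tau}$. Choose couplings whose exponentials equal $1+z_e$. The Fortuin--Kasteleyn coupling \cite[Section 1.4]{Gri} shows that two spins agree with probability $1/q+(1-1/q)\phi(x\leftrightarrow y)$. It therefore suffices to prove $\Delta(u,v)\geq0$.

Write $\Omega=A\sqcup B$, where $A=(\Z/2\Z)^j$ and $B=(\Z/2\Z)^k$. For each character $\chi$ of $A$, including the trivial one, let $f_\chi=|A|^{-1/2}\chi$ on $A$ and $f_\chi=0$ on $B$. Define $f_\psi$ in the same way for each character $\psi$ of $B$. By orthogonality of characters, these functions represent $\K$. Choose
\[
\epsilon_\chi=1,\qquad\epsilon_\psi=-1 .
\]

Each $\mu_x$ is a nonnegative combination of the counting measures on the following sets:
\begin{enumerate}
\item $\{(\sigma,\sigma+t):\sigma\in A\}$, for a fixed $t\in A$;
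\item $\{(\sigma'+t,\sigma'):\sigma'\in B\}$, for a fixed $t\in B$;
\item $(A\times B)\cup(B\times A)$.
\end{enumerate}
We check Lemma~\ref{lem:criterion} on each set, omitting the positive normalizing constants.

On a set of the first kind, $p_\psi=d_\psi=0$, while
\[
p_\chi=(1+\chi(t))\,\chi(\sigma),\qquad d_\chi=(1-\chi(t))\,\chi(\sigma).
\]
Every monomial is thus a nonnegative constant times a character of $A$, and its sum is nonnegative.

On a set of the second kind, $p_\chi=d_\chi=0$, while
\[
p_\psi=(1+\psi(t))\,\psi(\sigma'),\qquad d_\psi=(1-\psi(t))\,\psi(\sigma').
\]
The same conclusion follows.

On the third set, let $a\in A$ and $b\in B$ be the two spins. Put $\iota=1$ if $\sigma=a$, and $\iota=-1$ if $\sigma=b$. Our choice of signs gives
\[
p_\chi=\chi(a),\qquad d_\chi=\iota\,\chi(a),\qquad p_\psi=\psi(b),\qquad d_\psi=\iota\,\psi(b).
\]
Every monomial is a character of the group $A\times B\times\{\pm1\}$, so its sum is again nonnegative.
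\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:monotone}]
For the first inequality, reflect in the hyperplane $\{y:y_1=x_1+\frac12\}$. For the second, reflect in $\{y:y_1-y_2=x_1-x_2+1\}$. In both cases, $0$ and $x$ lie on the same side, and the image of $x$ is the point in the statement. In the first case, every edge that crosses the mirror joins a site to its image. In the second, no edge crosses the mirror, and the sites on it are posts.

Thus Theorem~\ref{thm:RC} applies to the free measure on every finite reflection-invariant set that contains these points. For $q\geq1$, the free measures increase stochastically to $\phi^0$ as the set grows to $\Z^d$ \cite[Chapter 4]{Gri}. A connection event is an increasing union of increasing local events, so its probabilities converge to its probability under $\phi^0$.
\end{proof}

The same criterion covers the remaining part of Theorem~\ref{thm:ON}. We include the argument for completeness and claim no novelty for it.

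\begin{proof}[Proof of Theorem~\ref{thm:ON} for $N\leq2$]
The case $N=1$ is the Potts model with $q=2$. For $N=2$, write $\sigma=(x,y)$ and $\sigma'=(x',y')$, and take
\[
p_1=x+x',\qquad d_1=x-x',\qquad p_2=y+y',\qquad d_2=y'-y .
\]
Since $\sigma\cdot\sigma'=\frac12(p_1^2+p_2^2)-1$, the vertical weight is a power series in $p_1,p_2$ with nonnegative coefficients. Posts are obtained as a limit. So it suffices to integrate the monomial $p_1^{k_1}d_1^{l_1}p_2^{k_2}d_2^{l_2}$ against the uniform measure on pairs.

Exchanging $\sigma$ and $\sigma'$ shows that this integral is $1+(-1)^{l_1+l_2}$ times the integral over the region $|x|\geq|x'|$. In this region we also have $|y'|\geq|y|$. Fix the four absolute values and average over the four independent signs. The average of $p_1^{k_1}d_1^{l_1}$ is zero if $k_1+l_1$ is odd. Otherwise it equals
\[
\tfrac12(|x|+|x'|)^{k_1}(|x|-|x'|)^{l_1}+\tfrac12(|x|-|x'|)^{k_1}(|x|+|x'|)^{l_1}\geq0 .
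\]
The average of $p_2^{k_2}d_2^{l_2}$ is nonnegative for the same reason, with $|y'|,|y|$ in place of $|x|,|x'|$. Lemma~\ref{lem:criterion} now applies.
\end{proof}

\begin{rmk}
Both proofs use two blocks with opposite signs. Three blocks would require three pairwise opposite signs. For the $O(N)$ model, where the blocks are the coordinates, Theorem~\ref{thm:ON} shows that no other argument can get around this obstruction. For the Potts model, we do not know whether one can.
\end{rmk}

\section{Conclusion and Further Questions}\label{sec:conclusion}

We have shown that the reflection inequality holds for all $O(N)$ ferromagnets precisely when $N\leq2$, and that it holds for infinitely many random-cluster models. The counterexample is defined through a succession of limits, and we have not estimated its size.

By Corollary~\ref{cor:lattice}, a proof of the inequality for the Heisenberg model on $\Z^d$, $d\geq3$, would have to use more than ferromagnetism and the mirror symmetry. The homogeneous case remains open.

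\begin{problem}
Let $N\geq3$. Does the nearest-neighbour $O(N)$ model on $\Z^d$ with a constant coupling satisfy the reflection inequality?
\end{problem}

Our construction uses small rotations of the spins and has no evident analogue for a finite spin space. The first integer $q\geq2$ not covered by Theorem~\ref{thm:RC} is $7$.

\begin{problem}
Does the ferromagnetic Potts model satisfy the reflection inequality for every integer $q\geq2$?
\end{problem}

\begingroup
\small
\begin{thebibliography}{99}

\bibitem{Abd} A. Abdesselam, \emph{Non-Abelian correlation inequalities and stable determinantal polynomials}, preprint, 2022.

\bibitem{ALR} A. Ayyer, S. Linusson and M. Ravichandran, \emph{The bunkbed problem and the random cluster model}, arXiv:2509.18788.

\bibitem{CR} R. A. \c{C}i\c{c}eksiz and M. Ravichandran, \emph{Negative correlation for forests and the $q<1$ random-cluster model}, arXiv:2610.00549.

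\bibitem{Dun} F. Dunlop, \emph{Correlation inequalities for multicomponent rotators}, Comm. Math. Phys. 49 (1976), 247--256.

\bibitem{GM} C. Garban and N. de Montgolfier, \emph{Regularity theory for lattice based harmonic maps and low temperature Gibbs measures of the spin-$O(N)$ model}, arXiv:2610.16833.

\bibitem{Gin} J. Ginibre, \emph{General formulation of Griffiths' inequalities}, Comm. Math. Phys. 16 (1970), 310--328.

\bibitem{GPZ} N. Gladkov, I. Pak and A. Zimin, \emph{The bunkbed conjecture is false}, Proc. Natl. Acad. Sci. USA 122 (2025), e2420725122.

\bibitem{Gri} G. Grimmett, \emph{The Random-Cluster Model}, Springer, 2006.

\bibitem{Hag} O. H\"aggstr\"om, \emph{Probability on bunkbed graphs}, Proceedings of FPSAC, 2003.

\bibitem{Hahn} E. L. Hahn, \emph{Spin echoes}, Phys. Rev. 80 (1950), 580--594.

\bibitem{Heg} G. C. Hegerfeldt, \emph{Correlation inequalities for Ising ferromagnets with symmetries}, Comm. Math. Phys. 57 (1977), 259--266.

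\bibitem{Hol} L. Hollom, \emph{The bunkbed conjecture is not robust to generalisation}, arXiv:2406.01790.

\bibitem{KPV} H. Kunz, C.-E. Pfister and P.-A. Vuillermot, \emph{Inequalities for some classical spin vector models}, J. Phys. A 9 (1976), 1673--1683.

\bibitem{LT} B. Lees and L. Taggi, \emph{Site monotonicity and uniform positivity for interacting random walks and the spin $O(N)$ model with arbitrary $N$}, Comm. Math. Phys. 376 (2020), 487--520.

\bibitem{Lev} P. L\'evy, \emph{Wiener's random function, and other Laplacian random functions}, Proc. Second Berkeley Symposium on Mathematical Statistics and Probability, 1951, 171--187.

\bibitem{MMS} A. Messager and S. Miracle-Sol\'e, \emph{Correlation functions and boundary conditions in the Ising ferromagnet}, J. Stat. Phys. 17 (1977), 245--262.

\bibitem{MMP} A. Messager, S. Miracle-Sol\'e and C.-E. Pfister, \emph{Correlation inequalities and uniqueness of the equilibrium state for the plane rotator ferromagnetic model}, Comm. Math. Phys. 58 (1978), 19--29.

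\bibitem{Sch} R. Schrader, \emph{New correlation inequalities for the Ising model and $P(\phi)$ theories}, Phys. Rev. B 15 (1977), 2798--2803.

\bibitem{Syl} G. S. Sylvester, \emph{The Ginibre inequality}, Comm. Math. Phys. 73 (1980), 105--114.

\end{thebibliography}
\endgroup

\end{document}
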